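\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Q}[thm]{Question}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\G{\mathcal{G}}
\def\H{\mathcal{H}}
\def\K{\mathcal{K}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\d{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

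\title[Amenable traces on exact groupoid $C^*$-algebras]{Amenable traces on exact groupoid $C^*$-algebras and quasidiagonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{Keywords: AF-embeddings, Cartan subalgebras, exactness, groupoid $C^*$-algebras, quasidiagonal traces.}

\begin{abstract}
Let $A$ be the reduced $C^*$-algebra of a second-countable twisted Hausdorff \'etale groupoid, and suppose that $A$ is exact. We prove that every amenable tracial state on $A$ is quasidiagonal. This answers a question of N.~Brown for all separable exact $C^*$-algebras with a Cartan subalgebra, with no appeal to the Universal Coefficient Theorem for $A$. The proof places $A$ inside the $C^*$-algebra of an amenable groupoid, to which precisely the amenable tracial states extend.

We give two applications: 1) a separable simple $C^*$-algebra with a Cartan subalgebra is AF-embeddable if and only if it is exact and quasidiagonal; 2) if the groupoid is minimal with compact unit space, then $A$ is quasidiagonal if and only if the groupoid has F{\o}lner sets.
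\end{abstract}

\maketitle

\section{Introduction}

Quasidiagonality of tracial states is one of the foundations of the classification of simple nuclear $C^*$-algebras. Quasidiagonal tracial states are always amenable, and N.~Brown asked whether the two notions agree \cite[Question~6.7(2)]{Bro06}. The theorem of Tikuisis, White and Winter \cite{TWW17}, as extended by Gabe \cite{Gab17}, gives a positive answer for faithful tracial states on separable exact $C^*$-algebras satisfying the Universal Coefficient Theorem (UCT). Schafhauser \cite{Sch20} went on to embed these algebras into simple AF-algebras. In general the answer is negative, as Ozawa has recently shown that the hyperfinite $\mathrm{II}_1$ factor is not quasidiagonal \cite{Oza26}. This leaves the exact case, where the obstacle is the UCT. It is an open problem for nuclear $C^*$-algebras, and it can fail for exact ones \cite{Ska88}.

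Groupoid $C^*$-algebras are a natural setting for the question. They include all separable $C^*$-algebras with a Cartan subalgebra \cite{Ren08}, and hence all classifiable $C^*$-algebras \cite{Li20}. The nuclear ones satisfy the UCT automatically \cite{Tu99,BL17}. Beyond the nuclear case, Li and Zhang \cite[Section~5.2]{LZ24} proved that amenable tracial states on an exact algebra $C^*_r(\G)$ are quasidiagonal, provided that $\G$ is essentially free and satisfies the strong Baum--Connes conjecture with coefficients. These two hypotheses serve to verify the UCT for a quotient of $C^*_r(\G)$. We ask whether exactness is enough by itself.

\begin{Q}\label{Q:main}
Let $\G$ be a second-countable locally compact Hausdorff \'etale groupoid with a twist $L$, such that $C^*_r(\G,L)$ is exact. Is every amenable tracial state on $C^*_r(\G,L)$ quasidiagonal?
\end{Q}

The UCT really can fail here, even in the presence of a faithful amenable tracial state (see Example~\ref{ex:nonUCT}). We therefore enlarge the algebra. Exactness provides an amenable action of $\G$ on a compact space $Y$, which we arrange to have convex fibres over the unit space. An amenable tracial state provides an \emph{invariant mean} on $\ell^\infty(\G)$ (see Definition~\ref{defn:mean}). By convexity, the mean picks out an equivariant measurable section of $Y$, and the tracial state extends along this section. This leads to our main result.

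\begin{introthm}[Theorem~\ref{thm:main} and Corollary~\ref{cor:general}]
Question~\ref{Q:main} has a positive answer. Moreover, if the unit space is compact, then there is a compact metrizable $\G$-space $Y$ such that $\G\ltimes Y$ is amenable, $C^*_r(\G,L)\subseteq C^*_r(\G\ltimes Y,L)$, and the following are equivalent for every tracial state $\tau$ on $C^*_r(\G,L)$:
\begin{enumerate}
\item $\tau$ is amenable;
\item the measure associated to $\tau$ carries an invariant mean;
\item $\tau$ extends to a tracial state on the nuclear $C^*$-algebra $C^*_r(\G\ltimes Y,L)$;
\item $\tau$ is quasidiagonal.
\end{enumerate}
\end{introthm}

Blackadar and Kirchberg \cite{BK97} raised the problem of whether every separable exact quasidiagonal $C^*$-algebra embeds into an AF-algebra. We solve it for simple $C^*$-algebras with a Cartan subalgebra, and we remove the UCT from Schafhauser's theorem for groupoid $C^*$-algebras.

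\begin{introcor}[Corollaries~\ref{cor:simpleAF} and~\ref{cor:BK}]
Let $A$ be a separable $C^*$-algebra with a Cartan subalgebra.
\begin{enumerate}
\item $A$ embeds into a simple unital AF-algebra if and only if it is exact and has a faithful amenable tracial state.
\item If $A$ is simple, then it embeds into an AF-algebra if and only if it is exact and quasidiagonal.
\end{enumerate}
\end{introcor}

Rosenberg's conjecture, proved in \cite{TWW17}, says that discrete groups with F{\o}lner sets have quasidiagonal reduced $C^*$-algebras. For groupoids, the existence of F{\o}lner sets is the \emph{fiberwise amenability} of Ma and Wu \cite{MW26}, which does not imply amenability. The conjecture nevertheless has the following counterpart.

\begin{introcor}[Corollary~\ref{cor:Rosenberg}]
Let $\G$ and $L$ be as in Question~\ref{Q:main}, with $\G$ minimal and its unit space compact. Then $C^*_r(\G,L)$ is quasidiagonal if and only if $\G$ is fiberwise amenable. In that case it embeds unitally into a simple AF-algebra with a unique tracial state.
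\end{introcor}

Several ideas below come from earlier work. Ozawa \cite{Oza00} showed how to pass from exactness to an amenable action for groups. Anantharaman-Delaroche \cite{AD16} did so for inner amenable \'etale groupoids. Since inner amenability is not automatic \cite{BuK26}, we prove what we need in Section~\ref{sec:exact}. Replacing a space by its probability measures is a device of Higson \cite{Hig00}, and the section in Lemma~\ref{lem:section} is a form of Zimmer's fixed point property \cite{Zim78}. The final quasidiagonality and embedding steps rest on \cite{TWW17,BL17,Sch20}.

Our argument needs the groupoid. It does not settle Brown's question for arbitrary exact $C^*$-algebras, nor the AF-embedding problem for all non-simple groupoid $C^*$-algebras.

\section{Preliminaries}\label{sec:prelim}

\subsection{Groupoids and their actions}

For background we refer to \cite{ADR00,BO08,Ren08}.

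\smallskip
\noindent\textbf{Convention: All groupoids are second-countable, locally compact, Hausdorff and \'etale. The unit space of $\G$ is denoted by $X$.}
\smallskip

We write $s,r$ for the source and range maps and $\G_x=s^{-1}(x)$. An open bisection $U$ determines a homeomorphism $\theta_U=r\circ(s|_U)^{-1}\colon s(U)\to r(U)$. A measure on $X$ is \emph{invariant} if every $\theta_U$ preserves it. The support of such a measure is an invariant set.

A groupoid $\H$ is \emph{amenable} if there are non-negative functions $P_j\in C_c(\H)$ such that
\[
\sum_{\beta\in\H_{r(\kappa)}}P_j(\beta)\to1
\quad\text{and}\quad
\sum_{\beta\in\H_{r(\kappa)}}|P_j(\beta)-P_j(\beta\kappa)|\to0
\]
uniformly for $\kappa$ in compact subsets of $\H$. Amenability passes to restrictions to closed invariant sets.

Suppose that $X$ is compact. By a \emph{$\G$-space} we mean a compact metrizable space $Y$ with a continuous map $p\colon Y\to X$ and a continuous action $(\gamma,y)\mapsto\gamma y$, defined when $s(\gamma)=p(y)$. These pairs form the groupoid $\G\ltimes Y$, in which $(\gamma,y)$ has source $y$ and range $\gamma y$. An open bisection $U\subseteq\G$ gives an isomorphism
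\[
\alpha_U\colon C_0(p^{-1}(s(U)))\to C_0(p^{-1}(r(U))),\qquad(\alpha_UF)(uy)=F(y)\quad(u\in U).
\]
For $h\in C(X)$ and $F\in C(Y)$ we abbreviate $(h\circ p)F$ to $hF$.

\subsection{Groupoid $C^*$-algebras}

We describe a twist by its Fell line bundle $L$ over $\G$. The untwisted case is $L=\G\times\CC$. Compactly supported continuous sections form a $*$-algebra $C_c(\G,L)$ under convolution, which we write as juxtaposition. Let $\ell^2(\G,L)$ be the Hilbert space of square-summable sections over the \emph{set} $\G$. Left convolution is a representation $\lambda$ on this space, namely the direct sum of all the regular representations, and $C^*_r(\G,L)$ is the closure of its image. Restriction to $X$ defines a faithful conditional expectation $E\colon C^*_r(\G,L)\to C_0(X)$.

For an open set $O\subseteq X$, the algebra $C^*_r(\G|_O,L)$ is the hereditary subalgebra generated by $C_0(O)$. Adjoining one unit $\infty$ gives a groupoid $\G^+$ over the one-point compactification of $X$, with $\infty$ isolated if $X$ is compact. Its reduced $C^*$-algebra is the unitization $C^*_r(\G,L)^+$.

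Let $X$ be compact and let $Y$ be a $\G$-space. We pull $L$ back to $\G\ltimes Y$ without changing notation. The formula $\iota(a)(\gamma,y)=a(\gamma)$ defines a unital $*$-homomorphism
\[
\iota\colon C^*_r(\G,L)\to C^*_r(\G\ltimes Y,L),
\]
because it turns the regular representation at $y$ into the one at $p(y)$. We have $E(\iota(a))=E(a)\circ p$. Since $E$ is faithful,
\begin{equation}\label{EQ:injective}
\iota\text{ is injective on }C^*_r(\G|_O,L)\text{ for every open set }O\subseteq p(Y).
\end{equation}
For an open bisection $U$, we also have
\begin{equation}\label{EQ:covariance}
\iota(a)F=\alpha_U(F)\iota(a)\qquad\text{for }a\in C_c(U,L)\text{ and }F\in C_0(p^{-1}(s(U))).
\end{equation}

\begin{thm}\label{thm:amenable}
Let $\H$ be an amenable groupoid with compact unit space and a twist $L$.
\begin{enumerate}
\item $C^*_r(\H,L)$ is nuclear \cite{Tak14} and satisfies the UCT \cite{BL17}.
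\item The full and reduced $C^*$-algebras coincide \cite{SW13}. Thus every $*$-homomorphism from $C_c(\H,L)$ to a $C^*$-algebra extends to $C^*_r(\H,L)$.
\end{enumerate}
\end{thm}

No continuity assumption is needed in (2). A $*$-homomorphism is contractive on $C(\H^{(0)})$, hence on sections supported in a bisection, and so it is continuous for the inductive limit topology.

\subsection{Tracial states}

Let $\tr$ denote the normalized trace on a matrix algebra.

\begin{defn}
A tracial state $\tau$ on a $C^*$-algebra $A$ is \emph{amenable} if there is a net of completely positive contractions $\phi_i\colon A\to M_{k(i)}$ such that $\tr\circ\phi_i\to\tau$ pointwise and $\phi_i(ab)-\phi_i(a)\phi_i(b)\to0$ in the $2$-norm of $\tr$ for all $a,b\in A$. It is \emph{quasidiagonal} if the latter convergence can be achieved in operator norm.
\end{defn}

Both properties pass to pointwise limits and to pull-backs along unital $*$-homomorphisms. By unitizing the maps $\phi_i$, one sees that $\tau$ has either property if and only if its unital extension to $A^+$ has it. We shall use the following results.

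\begin{thm}\label{thm:traces}
Let $\tau$ be a tracial state on a separable unital $C^*$-algebra $A$.
\begin{enumerate}
\item If $\tau$ is amenable and $A\subseteq B(H)$ is a unital inclusion, then $\tau$ extends to a state $\varphi$ on $B(H)$ with $\varphi(aT)=\varphi(Ta)$ for all $a\in A$ and $T\in B(H)$. If $A$ is nuclear, then $\tau$ is amenable \cite[Sections~6.2 and~6.3]{BO08}.
\item If $A$ is nuclear and satisfies the UCT, and $\tau$ is faithful, then $\tau$ is quasidiagonal \cite[Theorem~A]{TWW17}.
\item Under the hypotheses of \textup{(2)}, $A$ has a unital trace-preserving embedding into a simple AF-algebra with a unique tracial state \cite[Theorem~A]{Sch20}.
\end{enumerate}
\end{thm}

A tracial state on $C^*_r(\G,L)$ restricts to an invariant probability measure on $X$, called its \emph{associated measure}. Conversely, an invariant probability measure $\mu$ defines a tracial state $\tau_\mu(a)=\int E(a)\d\mu$ (see \cite[Lemmas~4.1 and~4.2]{LR19}). It is faithful when $\mu$ has full support.

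\section{Exactness and amenable actions}\label{sec:exact}

In this section $X$ is compact and $A=C^*_r(\G,L)$ is exact. We construct the space $Y$ of the main theorem. The first step is to extract a kernel on the set $\G$ from a matrix factorization of $\lambda$.

\begin{lem}\label{lem:kernel}
Let $K\subseteq\G$ be compact and $0<\delta<1$. Then there are $n\geq1$ and a positive semidefinite kernel $t\colon\G\times\G\to[0,1]$ such that, for all $g\in\G$ and all $k\in K$ with $s(k)=r(g)$,
\[
t(g,g)=1,\qquad\sum_{h\in\G}t(g,h)^2\leq n^2,\qquad t(g,kg)\geq1-\delta.
\]
\end{lem}

\begin{proof}
Choose finitely many contractions $a_i\in C_c(\G,L)$, each supported in a bisection, such that every $k\in K$ satisfies $|a_i(k)|=1$ for some $i$. By exactness, $\lambda$ is a nuclear map. So there are unital completely positive maps $\phi\colon A\to M_n$ and $\psi\colon M_n\to B(\ell^2(\G,L))$ with $\|\psi\phi(a_i)-\lambda(a_i)\|\leq\delta^2/2$ for all $i$. Stinespring's theorem gives a Hilbert space $\K$ and an isometry $W\colon\ell^2(\G,L)\to\CC^n\otimes\K$ with $\psi(b)=W^*(b\otimes1)W$.

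For each $g\in\G$ fix a unit vector $\zeta_g\in L_g\subseteq\ell^2(\G,L)$. Let $T_g\colon\CC^n\to\K$ be the operator determined by $W\zeta_g=\sum_je_j\otimes T_ge_j$, and put $\rho_g=T_gT_g^*$. This is a positive operator of trace one and rank at most $n$. The vectors $W\zeta_g$ are orthonormal, so Bessel's inequality gives
\begin{equation}\label{EQ:Bessel}
\sum_{g\in\G}\langle\rho_gv,v\rangle=\sum_{j=1}^n\sum_{g\in\G}|\langle e_j\otimes v,W\zeta_g\rangle|^2\leq n\|v\|^2\qquad(v\in\K).
\end{equation}
Define $t(g,h)=\Tr(\rho_g^{1/2}\rho_h^{1/2})$. This is the Gram kernel of a family of positive operators of Hilbert--Schmidt norm one. Hence it is positive semidefinite, takes values in $[0,1]$, and equals $1$ on the diagonal. As $\rho_g^{1/2}\rho_h^{1/2}$ has rank at most $n$,
\[
t(g,h)^2\leq n\|\rho_g^{1/2}\rho_h^{1/2}\|_2^2=n\Tr(\rho_g\rho_h).
\]
Summing over $h$ and using \eqref{EQ:Bessel} proves the second assertion.

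Now let $k\in K$ with $s(k)=r(g)$, and choose $i$ with $|a_i(k)|=1$. Then $\lambda(a_i)\zeta_g$ is a unimodular multiple of $\zeta_{kg}$. Writing $b^{\mathsf T}$ for the transpose of the contraction $b=\phi(a_i)$, we get
\[
|\Tr(T_{kg}^*T_gb^{\mathsf T})|=|\langle\psi(b)\zeta_g,\zeta_{kg}\rangle|\geq1-\delta^2/2.
\]
Therefore $\|T_{kg}^*T_g\|_1\geq1-\delta^2/2$. Choose a unitary $u\in M_n$ with $\Tr(T_{kg}^*T_gu)=\|T_{kg}^*T_g\|_1$, so that $\|T_gu-T_{kg}\|_2\leq\delta$. Since $\rho_g=(T_gu)(T_gu)^*$, the Powers--St{\o}rmer inequality yields
\[
2-2t(g,kg)=\|\rho_g^{1/2}-\rho_{kg}^{1/2}\|_2^2\leq\|\rho_g-\rho_{kg}\|_1\leq2\delta.\qedhere
\]
\end{proof}

The kernel $t$ carries no information about where its large entries lie. It does bound their number in each row, and this turns out to be sufficient.

\begin{prop}\label{prop:A}
Let $K\subseteq\G$ be compact and $\varepsilon>0$. Then there are a compact set $C\subseteq\G$ and probability measures $\xi_g$ on the finite sets $Cg$, for $g\in\G$, such that
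\[
\|\xi_{kg}-\xi_g\|_1\leq\varepsilon\qquad\text{whenever }k\in K\text{ and }s(k)=r(g).
\]
\end{prop}

\begin{proof}
We may assume that $K=K^{-1}\supseteq X$. Choose $0<\delta<1$ with $8\delta+2\sqrt{6\delta}\leq\varepsilon$, and take $t$ and $n$ from Lemma~\ref{lem:kernel}. The pointwise cube $t^3$ is positive semidefinite and symmetric, with row sums at most $n^2$. By the Schur test, it is the matrix of a positive operator $R$ on $\ell^2(\G)$ of norm at most $n^2$. The unit vectors $v_g=R^{1/2}\delta_g$ satisfy
\[
\|v_g-v_{kg}\|^2=2-2t(g,kg)^3\leq6\delta\qquad(k\in K).
\]

For $\eta>0$, obtain $R_\eta$ from $R$ by deleting the entries where $t<\eta$. Then $\|R-R_\eta\|\leq\eta n^2$, and every row and column of $R_\eta$ has at most $n^2/\eta^2$ non-zero entries. Approximate the square root on $[0,n^2]$ by a polynomial, and evaluate that polynomial at $R_\eta$ for small $\eta$. We obtain an operator $S$ with $\|S-R^{1/2}\|\leq\delta$ and an integer $N$ bounding the number of non-zero entries in every row and column of $S$.

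Put $w_g=S\delta_g/\|S\delta_g\|$ and $\omega_g=|w_g|^2$. Then $\|w_g-v_g\|\leq2\delta$, and the probability measures $\omega_g$ satisfy
\[
\|\omega_g-\omega_{kg}\|_1\leq2\|w_g-w_{kg}\|\leq\varepsilon\qquad(k\in K).
\]
Moreover, each set $\Omega_h=\{g:\omega_g(h)>0\}$ has at most $N$ elements.

Make $\G$ a graph by joining $g$ to $kg$ for $k\in K$. Choose a base point in each connected component of the induced graph on $\Omega_h$. For $g\in\Omega_h$, let $c(h,g)$ be the base point of the component containing $g$. Then $c(h,g)\in K^Ng$. Set $C=K^N$ and
\[
\xi_g=\sum_{h:\,\omega_g(h)>0}\omega_g(h)\,\delta_{c(h,g)}.
\]
If $k\in K$ and both $g$ and $kg$ belong to $\Omega_h$, then $c(h,g)=c(h,kg)$. Comparing the two sums term by term gives $\|\xi_g-\xi_{kg}\|_1\leq\|\omega_g-\omega_{kg}\|_1\leq\varepsilon$.
\end{proof}

The measures $\xi_g$ need not depend continuously on $g$. We now build a $\G$-space on which they become continuous.

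Regard $C(X)$ as a subalgebra of $\ell^\infty(\G)$ by composing with $r$. For $O\subseteq X$ open, let $\ell^\infty_O$ consist of the $f\in\ell^\infty(\G)$ that vanish outside $r^{-1}(C)$ for some compact $C\subseteq O$. An open bisection $U$ defines an isometric $*$-isomorphism
\[
\alpha_U\colon\ell^\infty_{s(U)}\to\ell^\infty_{r(U)},\qquad(\alpha_Uf)(ug)=f(g)\quad(u\in U).
\]

Fix increasing compact sets $K_j$ whose interiors cover $\G$. Apply Proposition~\ref{prop:A} to $K_j$ and $1/j$, obtaining $C_j$ and $\xi^j$. For each $j$, choose finitely many open bisections $V_{j,i}$ and non-negative functions $h_{j,i}\in C_c(V_{j,i})$ with $\sum_ih_{j,i}=1$ on $C_j$. Define $f_{j,i}\in\ell^\infty_{s(V_{j,i})}$ by
\[
f_{j,i}(g)=h_{j,i}(\gamma)\,\xi^j_g(\gamma g)\qquad\text{for }\gamma\in V_{j,i}\text{ with }s(\gamma)=r(g).
\]

Let $D\subseteq\ell^\infty(\G)$ be the smallest $C^*$-algebra that contains $C(X)$ and all the $f_{j,i}$, and is closed under $f\mapsto\alpha_U(hf)$ for $U$ in a fixed countable basis of open bisections and $h\in C_c(s(U))$. It is separable. Partitions of unity show that $\alpha_U(D\cap\ell^\infty_{s(U)})=D\cap\ell^\infty_{r(U)}$ for every open bisection $U$.

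Write $D=C(Y_0)$. The inclusion $C(X)\subseteq D$ gives a surjection $p_0\colon Y_0\to X$. Evaluation at $g\in\G$ is a point $\hat g\in Y_0$ over $r(g)$, and these points are dense. Since $D\cap\ell^\infty_O=C_c(p_0^{-1}(O))$, each $\alpha_U$ induces a homeomorphism $p_0^{-1}(s(U))\to p_0^{-1}(r(U))$, which sends $\hat g$ to $\widehat{ug}$. By density, these homeomorphisms cover the maps $\theta_U$ and are compatible with restrictions, products and inverses. Thus $Y_0$ is a $\G$-space.

\begin{defn}\label{defn:Y}
Let $Y$ be the set of all $\omega\in\Prob(Y_0)$ that are concentrated on a single fibre $p_0^{-1}(x)$, and write $p(\omega)=x$. We let $\G$ act on $Y$ by pushing measures forward.
\end{defn}

\begin{prop}\label{prop:Y}
$Y$ is a $\G$-space, $p$ is surjective, and $\G\ltimes Y$ is amenable.
\end{prop}

\begin{proof}
The set $Y$ is the preimage of the point masses under $(p_0)_*$. Hence it is compact and metrizable, and $p$ is continuous and surjective. Let $\gamma_0$ lie in an open bisection $U$, and let $h\in C_c(r(U))$ equal $1$ near $r(\gamma_0)$. For $\gamma$ near $\gamma_0$ and $F\in C(Y_0)$, we have $(\gamma\omega)(F)=\omega(\alpha_{U^{-1}}(hF))$. So the action is continuous.

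Define
\[
P^0_j(\gamma,y)=\sum_{i:\,\gamma\in V_{j,i}}f_{j,i}(y),\qquad P_j(\gamma,\omega)=\sum_{i:\,\gamma\in V_{j,i}}\omega(f_{j,i})=\int P_j^0(\gamma,y)\d\omega(y).
\]
Each $f_{j,i}$ is supported over a compact subset of $s(V_{j,i})$. Therefore $P_j^0$ and $P_j$ are non-negative, continuous and compactly supported on $\G\ltimes Y_0$ and $\G\ltimes Y$, respectively. By construction, $P_j^0(\gamma,\hat g)=\xi_g^j(\gamma g)$. We claim that
\begin{equation}\label{EQ:amenable}
\sum_{\gamma\in\G_{p_0(y)}}P_j^0(\gamma,y)=1,\qquad\sum_{\gamma\in\G_{r(k)}}|P_j^0(\gamma,ky)-P_j^0(\gamma k,y)|\leq\frac1j
\end{equation}
for all $y\in Y_0$ and all $k$ in the interior of $K_j$ with $s(k)=p_0(y)$.

For $y=\hat g$, this is the conclusion of Proposition~\ref{prop:A}. The first sum equals the continuous function $\sum_if_{j,i}(y)$, so the first identity holds everywhere. For the second, let $\hat g_l\to y$. Since $\G$ is \'etale, there are $k_l\to k$ with $s(k_l)=r(g_l)$. Any finitely many distinct elements of $\G_{r(k)}$ are likewise limits of distinct elements of $\G_{r(k_l)}$. Thus every finite partial sum is at most $1/j$, which proves the claim.

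Integrating \eqref{EQ:amenable} against $\omega\in Y$ gives the same two estimates for $P_j$.
\end{proof}

\section{Extension of tracial states}\label{sec:extension}

Until Corollary~\ref{cor:general}, we keep the assumptions and notation of Section~\ref{sec:exact}.

\begin{defn}\label{defn:mean}
An \emph{invariant mean} on $\G$ is a state $m$ on $\ell^\infty(\G)$ such that $m(\alpha_Uf)=m(f)$ for all open bisections $U$ and all $f\in\ell^\infty_{s(U)}$. Its restriction to $C(X)$ is an invariant probability measure $\mu$, and we say that $\mu$ \emph{carries} $m$.
\end{defn}

This notion does not involve the twist.

\begin{lem}\label{lem:mean}
The measure associated to an amenable tracial state on $A$ carries an invariant mean.
\end{lem}

\begin{proof}
Let $\varphi$ be the extension of the tracial state to $B(\ell^2(\G,L))$ from Theorem~\ref{thm:traces}(1). Put $m(f)=\varphi(M_f)$, where $M_f$ is multiplication by $f\in\ell^\infty(\G)$. Since $M_h=\lambda(h)$ for $h\in C(X)$, the state $m$ restricts to the associated measure.

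Let $f\in\ell^\infty_{s(U)}$ vanish outside $r^{-1}(C)$, with $C\subseteq s(U)$ compact. By a partition of unity, we may assume that $L|_U$ is trivial. Choose $a\in C_c(U,L)$ with $|a|=1$ on $U\cap s^{-1}(C)$. Then $\lambda(a)M_f\lambda(a)^*=M_{\alpha_Uf}$ and $M_f\lambda(a^*a)=M_f$. Hence $m(\alpha_Uf)=\varphi(M_f\lambda(a^*a))=m(f)$.
\end{proof}

The next lemma is the reason for working with $Y$ instead of $Y_0$.

\begin{lem}\label{lem:section}
Suppose that $\mu$ carries an invariant mean. Then there is a Borel map $\sigma\colon X\to Y$ with $p(\sigma(x))=x$ for $\mu$-almost every $x$, such that for every open bisection $U$,
\begin{equation}\label{EQ:equivariant}
\sigma(r(u))=u\,\sigma(s(u))\qquad\text{for }\mu\text{-almost every }s(u),\ u\in U.
\end{equation}
The measure $\nu=\sigma_*\mu$ is invariant for $\G\ltimes Y$, and its support $Z$ satisfies $p(Z)=\supp\mu$.
\end{lem}

\begin{proof}
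The mean $m$ restricts to a probability measure on $Y_0$ whose image under $p_0$ is $\mu$. Disintegrating it, we get a Borel map $\sigma\colon X\to Y$ with $p(\sigma(x))=x$ almost everywhere and
\[
m(F)=\int_X\sigma(x)(F)\d\mu(x)\qquad(F\in D).
\]
Let $F\in D\cap\ell^\infty_{s(U)}$ and $h\in C_c(s(U))$. By the invariance of $m$ and of $\mu$,
\[
\int h(x)\,\sigma(x)(F)\d\mu(x)=m(hF)=m(\alpha_U(hF))=\int h(x)\,\sigma(\theta_Ux)(\alpha_UF)\d\mu(x).
\]
As $h$ is arbitrary, $\sigma(\theta_Ux)(\alpha_UF)=\sigma(x)(F)$ for almost every $x\in s(U)$. Letting $F$ run through a countable dense set proves \eqref{EQ:equivariant}.

It follows from \eqref{EQ:equivariant} and the invariance of $\mu$ that $\int\alpha_UF\d\nu=\int F\d\nu$ for $F\in C_0(p^{-1}(s(U)))$. So $\nu$ is invariant. The last assertion holds because $p_*\nu=\mu$ and $Z$ is compact.
\end{proof}

In the situation of Lemma~\ref{lem:section}, $Z$ is a $\G$-space and $\G\ltimes Z$ is amenable. The algebra
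\[
B_Z=C^*_r(\G\ltimes Z,L)
\]
is therefore nuclear and satisfies the UCT. It has the faithful tracial state $\tau_\nu$, and the canonical map $\iota\colon A\to B_Z$ satisfies $\tau_\nu\circ\iota=\tau_\mu$. When $\G$ is not essentially free, there may be other tracial states with associated measure $\mu$ (see \cite{LZ24}). They all extend as well.

\begin{prop}\label{prop:extension}
Suppose that $\mu$ carries an invariant mean, and let $\tau$ be any tracial state on $A$ with associated measure $\mu$. Then $\tau=\tilde\tau\circ\iota$ for some tracial state $\tilde\tau$ on $B_Z$.
\end{prop}

\begin{proof}
Let $\pi$ be the GNS representation of $\tau$, and let $M=\pi(A)''$, with its faithful normal trace $\tau_M$. We identify $\pi(C(X))''$ with $L^\infty(X,\mu)$. We shall extend $\pi$ to a $*$-homomorphism $\Pi\colon B_Z\to M$; then $\tilde\tau=\tau_M\circ\Pi$ is as required.

Define a unital $*$-homomorphism $\rho\colon C(Z)\to L^\infty(X,\mu)\subseteq M$ by $\rho(F)=F\circ\sigma$. Then $\rho(h\circ p)=\pi(h)$ for $h\in C(X)$. Let $U$ be an open bisection and $a\in C_c(U,L)$. The identity $\pi(a)f=(f\circ\theta_U^{-1})\pi(a)$ holds for $f\in C_0(s(U))$. Since $\theta_U$ preserves $\mu$, it extends by weak continuity to $f\in L^\infty(s(U),\mu)$. Together with \eqref{EQ:equivariant}, this gives
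\begin{equation}\label{EQ:covM}
\pi(a)\rho(F)=\rho(\alpha_UF)\pi(a)\qquad\text{for }F\in C_0(Z\cap p^{-1}(s(U))).
\end{equation}

Given a compact set $K\subseteq\G$, choose finitely many $a_i\in C_c(\G,L)$, each supported in an open bisection, with $\sum_i|a_i(\gamma)|^2=1$ for $\gamma\in K$. If $b\in C_c(\G,L)$ is supported in $K$ and $\Psi\in C_c(\G\ltimes Z,L)$ is supported over $K$, then
\begin{equation}\label{EQ:frame}
b=\sum_ia_iE(a_i^*b)\qquad\text{and}\qquad\Psi=\sum_i\iota(a_i)E(\iota(a_i)^*\Psi).
\end{equation}
Indeed, the $i$-th summands are the pointwise products of $|a_i|^2$ with $b$ and with $\Psi$.

In particular, every $\Psi\in C_c(\G\ltimes Z,L)$ is a finite sum $\sum_j\iota(b_j)F_j$ with $b_j\in C_c(\G,L)$ and $F_j\in C(Z)$. We set
\[
\Pi(\Psi)=\sum_j\pi(b_j)\rho(F_j).
\]
To see that this is well defined, choose the $a_i$ for a compact set containing the supports of all the $b_j$. By \eqref{EQ:frame},
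\[
\sum_j\pi(b_j)\rho(F_j)=\sum_i\pi(a_i)\rho\Big(\sum_jE(a_i^*b_j)F_j\Big)=\sum_i\pi(a_i)\rho\big(E(\iota(a_i)^*\Psi)\big),
\]
and the right-hand side vanishes if $\Psi=0$.

Next let $b\in C_c(U,L)$ and $F\in C(Z)$. Choose $h\in C_c(r(U))$ equal to $1$ on $r(\supp b)$, and put $F'=\alpha_{U^{-1}}(hF)$. By \eqref{EQ:covariance} and \eqref{EQ:covM},
\[
F\iota(b)=\iota(b)F'\qquad\text{and}\qquad\rho(F)\pi(b)=\pi(b)\rho(F').
\]
Such sections $b$ span $C_c(\G,L)$, so these relations show that $\Pi$ preserves products and adjoints. By Theorem~\ref{thm:amenable}(2), $\Pi$ extends to $B_Z$, and $\Pi\circ\iota=\pi$.
\end{proof}

We can now answer Question~\ref{Q:main}. By \eqref{EQ:injective} and Proposition~\ref{prop:Y}, $A$ is a unital subalgebra of the nuclear $C^*$-algebra $C^*_r(\G\ltimes Y,L)$.

\begin{thm}\label{thm:main}
Let $\G$ have compact unit space, and suppose that $A=C^*_r(\G,L)$ is exact. Let $Y$ be as in Definition~\ref{defn:Y}. For a tracial state $\tau$ on $A$ with associated measure $\mu$, the following are equivalent:
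\begin{enumerate}
\item $\tau$ is amenable;
\item $\mu$ carries an invariant mean;
\item $\tau$ extends to a tracial state on $C^*_r(\G\ltimes Y,L)$;
\item $\tau$ is quasidiagonal.
\end{enumerate}
\end{thm}

\begin{proof}
``(1) $\Rightarrow$ (2)'' is Lemma~\ref{lem:mean}.

``(2) $\Rightarrow$ (3)'': Compose the tracial state $\tilde\tau$ of Proposition~\ref{prop:extension} with the restriction homomorphism $C^*_r(\G\ltimes Y,L)\to B_Z$.

``(2) $\Rightarrow$ (4)'': For $0<\varepsilon<1$, the tracial state $(1-\varepsilon)\tilde\tau+\varepsilon\tau_\nu$ on $B_Z$ is faithful. It is quasidiagonal by Theorems~\ref{thm:amenable}(1) and~\ref{thm:traces}(2). Letting $\varepsilon\to0$, we see that $\tilde\tau$ is quasidiagonal, and hence so is $\tau=\tilde\tau\circ\iota$.

``(3) $\Rightarrow$ (1)'' holds because tracial states on nuclear $C^*$-algebras are amenable, and ``(4) $\Rightarrow$ (1)'' holds by definition.
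\end{proof}

\begin{cor}\label{cor:general}
Let $\G$ have an arbitrary unit space. If $C^*_r(\G,L)$ is exact, then all its amenable tracial states are quasidiagonal. In particular, this holds for every separable exact $C^*$-algebra with a Cartan subalgebra.
\end{cor}

\begin{proof}
The unitization $C^*_r(\G^+,L)$ is exact, and an amenable tracial state has an amenable extension to it. Apply Theorem~\ref{thm:main} to $\G^+$. For the last statement, recall that a separable $C^*$-algebra with a Cartan subalgebra is of the form $C^*_r(\G,L)$ by \cite{Ren08}.
\end{proof}

\begin{rem}
The amenable tracial states on a unital $C^*$-algebra form a face of the tracial state space \cite[Section~6.3]{BO08}. In the setting of Theorem~\ref{thm:main}, the quasidiagonal ones therefore form a face too. This fails for general $C^*$-algebras \cite{Mor26}.
\end{rem}

\section{Applications}\label{sec:applications}

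\subsection{AF-embeddings}

All the embedding results below come from the following consequence of Section~\ref{sec:extension}.

\begin{prop}\label{prop:AF}
Let $X$ be compact, let $C^*_r(\G,L)$ be exact, and let $\mu$ carry an invariant mean. Then there is a unital $*$-homomorphism from $C^*_r(\G,L)$ to a simple AF-algebra with a unique tracial state, which pulls that state back to $\tau_\mu$. It is injective on $C^*_r(\G|_O,L)$ for every open set $O\subseteq\supp\mu$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:traces}(3) to $(B_Z,\tau_\nu)$ and compose with $\iota$. Injectivity follows from \eqref{EQ:injective}, since $p(Z)=\supp\mu$.
\end{proof}

\begin{cor}\label{cor:simpleAF}
$C^*_r(\G,L)$ embeds into a simple unital AF-algebra if and only if it is exact and has a faithful amenable tracial state.
\end{cor}

\begin{proof}
The two conditions are necessary for any $C^*$-algebra (see \cite{Sch20}). Conversely, extend a faithful amenable tracial state to $C^*_r(\G^+,L)$. Its associated measure has $X$ in its support and carries an invariant mean by Lemma~\ref{lem:mean}. Apply Proposition~\ref{prop:AF} to $\G^+$ with $O=X$.
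\end{proof}

The next example, built on Skandalis's counterexample, shows that Corollary~\ref{cor:simpleAF} reaches algebras outside the scope of \cite{Gab17,Sch20}.

\begin{ex}\label{ex:nonUCT}
Let $\Gamma$ be a cocompact lattice in $\mathrm{Sp}(2,1)$, with a word length $|\cdot|$, and put $B=C^*_r(\Gamma)$. The group $\Gamma$ is exact, and the map $B\otimes_{\max}B\to B\otimes_{\min}B$ is not an isomorphism in $K$-theory \cite[Section~4]{Ska88}.

By exactness, there is a metrizable equivariant compactification $W$ of $\Gamma$ on which the action is amenable and to which all the bounded functions $c_k(g)=|kg|-|g|$, $k\in\Gamma$, extend continuously. Let $\Gamma$ act on $W\times\ZZ$ by $k(w,n)=(kw,n-c_k(w))$, and add a fixed point $\infty$ as the limit for $n\to+\infty$. Let $\G$ be the restriction of the transformation groupoid to the compact open set $X=(W\times\ZZ_{\geq0})\cup\{\infty\}$. Then $A=C^*_r(\G)$ is exact, being a corner of a reduced crossed product by $\Gamma$.

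The points $x=(g,n)$ with $g\in\Gamma$ are dense in $X$. Their fibres $\G_x$ are finite, because the action preserves $|g|+n$. The normalized counting measure on a finite fibre is an invariant mean, so a convex combination of these is carried by a measure $\mu$ of full support. Thus $\tau_\mu$ is faithful and amenable, and $A$ embeds into a simple AF-algebra.

However, $A$ does not satisfy the UCT. If it did, $A\otimes_{\max}B\to A\otimes_{\min}B$ would be an isomorphism in $K$-theory \cite{Ska88}. The fixed point gives an extension $0\to I\to A\to B\to0$ with $I$ nuclear, which stays exact after taking either tensor product with $B$. The five lemma would then show that $B\otimes_{\max}B\to B\otimes_{\min}B$ is an isomorphism in $K$-theory, a contradiction.
\end{ex}

Recall that a separable $C^*$-algebra $A$ is \emph{quasidiagonal} if there are completely positive contractions $\phi_n\colon A\to M_{k(n)}$ with $\|\phi_n(ab)-\phi_n(a)\phi_n(b)\|\to0$ and $\|\phi_n(a)\|\to\|a\|$ for all $a,b\in A$. The following result does not require a unit.

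\begin{cor}\label{cor:BK}
Let $\G$ be minimal. Then $A=C^*_r(\G,L)$ embeds into an AF-algebra if and only if it is exact and quasidiagonal. In particular, this holds for every separable simple $C^*$-algebra with a Cartan subalgebra.
\end{cor}

\begin{proof}
Both properties pass from AF-algebras to their subalgebras. Conversely, assume that $A$ is exact and quasidiagonal. Fix a non-empty relatively compact open set $O\subseteq X$ and put $A_O=C^*_r(\G|_O,L)$. By minimality, $A_O$ is a full hereditary subalgebra of $A$, so the two algebras are stably isomorphic \cite{Bro77}. It is therefore enough to embed $A_O$. For this we construct an amenable tracial state on $A_O^+$ that is non-zero on $A_O$.

Choose positive contractions $e\in C_c(X)$ and $h\in C_c(O)$ such that $e=1$ on $O$ and $h=1$ on a non-empty open set $O'$. Every point of $\supp e$ is the source of an arrow with range in $O'$. By compactness, there are $b_1,\dots,b_N\in C_c(\G,L)$, supported in bisections with range in $O'$, such that $\sum_ib_i^*b_i=1$ on $\supp e$. Thus
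\[
hb_i=b_i\qquad\text{and}\qquad\Big(\sum_ib_i^*b_i\Big)e=e.
\]

Let $\phi_n$ witness quasidiagonality, and let $\Phi\colon A\to\prod M_{k(n)}/\bigoplus M_{k(n)}$ be the induced $*$-homomorphism. Let $p_n$ and $q_n$ be the spectral projections of $\phi_n(e)$ and $\phi_n(h)$ for the interval $(1/2,1]$, and let $\bar p$ and $\bar q$ be their classes in the quotient. Note that $p_n\neq0$ for large $n$.

If $ea=a$, then $\bar p\Phi(a)=\Phi(a)$, because $\Phi(a)=\Phi(e)^l\Phi(a)$ and $\|(1-\bar p)\Phi(e)^l\|\leq2^{-l}$ for all $l$. In the same way, $\bar q\Phi(b_i)=\Phi(b_i)$. Since $\bar p$ is a right multiple of $\Phi(e)$, we obtain
\[
\sum_i\bar p\,\Phi(b_i)^*\bar q\,\Phi(b_i)\bar p=\bar p.
\]
For large $n$, the column $(q_n\phi_n(b_i)p_n)_{i=1}^N$ is therefore injective on the range of $p_n$. Hence $\rank p_n\leq N\rank q_n$.

Define $\psi_n\colon A_O\to p_nM_{k(n)}p_n$ by $\psi_n(a)=p_n\phi_n(a)p_n$. For $a\in A_O$ we have $ea=a=ae$, so $\|\psi_n(a)-\phi_n(a)\|\to0$. Thus the maps $\psi_n$ are asymptotically multiplicative, and
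\[
\Tr\psi_n(h)\geq\Tr(q_n\psi_n(h))\geq\big(\tfrac12-o(1)\big)\rank q_n\geq\big(\tfrac1{2N}-o(1)\big)\rank p_n.
\]
Unitize the $\psi_n$, compose with the normalized traces, and pass to a convergent subsequence. The limit is an amenable tracial state $\tau$ on $A_O^+$ with $\tau(h)\geq1/(2N)$.

The support of the associated measure meets $O$, and so contains $O$ by minimality. Lemma~\ref{lem:mean} and Proposition~\ref{prop:AF}, applied to $(\G|_O)^+$, now embed $A_O$ into an AF-algebra. The last statement follows from \cite{Ren08}, since simplicity forces the groupoid to be minimal.
\end{proof}

\subsection{F{\o}lner sets and quasidiagonality}

In this subsection $X$ is compact. Following \cite{MW26}, we call $\G$ \emph{fiberwise amenable} if for every compact $K\subseteq\G$ and $\varepsilon>0$ there is a non-empty finite set $F\subseteq\G$ with $|KF|\leq(1+\varepsilon)|F|$. Almost finite groupoids are examples \cite{MW26}. The classical argument for groups gives the following.

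\begin{lem}\label{lem:Folner}
$\G$ is fiberwise amenable if and only if it has an invariant mean.
\end{lem}

\begin{proof}
Suppose that $\G$ is fiberwise amenable. Take increasing compact sets $K_j=K_j^{-1}\supseteq X$ whose interiors cover $\G$, and non-empty finite sets $F_j$ with $|K_jF_j\setminus F_j|\leq|F_j|/j$. Let $U$ be an open bisection, and let $f\in\ell^\infty(\G)$ vanish outside $r^{-1}(C)$, with $C\subseteq s(U)$ compact. Once $K_j$ contains $U\cap s^{-1}(C)$, the averages of $f$ and $\alpha_Uf$ over $F_j$ differ by at most $2\|f\|_\infty/j$. Hence any weak$^*$ cluster point of these averages is an invariant mean.

Suppose that $\G$ is not fiberwise amenable. Replacing a compact set by a power of it, we find a compact $K$ with $|KF|\geq2|F|$ for all finite $F$. Hall's marriage theorem gives injections $t_1,t_2\colon\G\to\G$ with disjoint ranges and $t_l(g)\in Kg$. Cover $K$ by finitely many compact subsets of open bisections $U_i$. For each $l$, we can then partition $\G$ into sets $S_i$ with $1_{S_i}\in\ell^\infty_{s(U_i)}$ and $\alpha_{U_i}1_{S_i}=1_{t_l(S_i)}$. An invariant mean would give mass one to both $t_1(\G)$ and $t_2(\G)$, which is impossible.
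\end{proof}

\begin{cor}\label{cor:Rosenberg}
Let $\G$ be minimal with compact unit space, and suppose that $A=C^*_r(\G,L)$ is exact. Then the following are equivalent:
\begin{enumerate}
\item $\G$ is fiberwise amenable;
\item $A$ embeds unitally into a simple AF-algebra with a unique tracial state;
\item $A$ is quasidiagonal;
\item $A$ has an amenable tracial state.
\end{enumerate}
\end{cor}

\begin{proof}
``(1) $\Rightarrow$ (2)'': Lemma~\ref{lem:Folner} provides an invariant mean. The measure carrying it has full support by minimality, so Proposition~\ref{prop:AF} applies with $O=X$.

``(2) $\Rightarrow$ (3)'' is immediate, and ``(3) $\Rightarrow$ (4)'' holds for every unital $C^*$-algebra \cite[Proposition~7.1.6]{BO08}.

``(4) $\Rightarrow$ (1)'': Combine Lemmas~\ref{lem:mean} and~\ref{lem:Folner}.
\end{proof}

\end{document}
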